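\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[text={6.0in,8.6in},centering]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\di}{\mathsf{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\GG}{\mathcal G}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}
\title[Quantum ergodicity on $\RCD$ spaces]{Wasserstein geodesics, eigenfunctions and quantum ergodicity on $\RCD$ spaces}
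\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the high-frequency correspondence between the Laplacian and geodesics holds under a synthetic lower Ricci bound. On $\RCD(K,\infty)$ spaces, Wasserstein geodesics are semiclassical limits of the Schr\"odinger flow. On compact non-collapsed $\RCD(K,n)$ spaces without boundary we construct the geodesic flow, prove an averaged Egorov theorem, and deduce Shnirelman's theorem: if the flow is ergodic, almost all Laplace eigenfunctions equidistribute. The proofs use optimal transport and the heat flow in complex time, and no coordinates.
\end{abstract}
\maketitle

\section{Introduction}
Optimal transport has become a tool for studying Laplace eigenfunctions, including on spaces where the classical methods are unavailable. Steinerberger \cite{Ste} conjectured that the normalized positive and negative parts of an eigenfunction of eigenvalue $\lambda$ are at Wasserstein distance of order $\lambda^{-1/2}$. De Ponti and Farinelli \cite{DPF} proved the lower bound on $\RCD(K,\infty)$ spaces of finite measure. Their argument needs no local analysis of the eigenfunction. It compares the Wasserstein and Hellinger distances through the heat flow, following Luise and Savar\'e \cite{LS}. On closed manifolds the upper bound is due to Carroll, Massaneda and Ortega-Cerd\`a \cite{CMO} for $p=1$ and to Mukherjee \cite{Muk} for every $p$.

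These results describe an eigenfunction at the scale of its wavelength. At the scale of the whole space, the basic question is where its mass lies, that is, how
\begin{equation}\label{eq:question}
W_p(\phi_j^2\,\mm,\bar\mm),\qquad \bar\mm:=\mm/\mm(X),
\end{equation}
behaves along an orthonormal basis $(\phi_j)$ of eigenfunctions. On a smooth closed manifold this is governed by the geodesic flow. By the quantum ergodicity theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Shn,Zel,CdV}, ergodicity of the flow forces \eqref{eq:question} to tend to zero along a subsequence of density one. The proof goes through pseudodifferential calculus and Egorov's theorem.

On an $\RCD$ space there is no such calculus, the singular set can be dense, and there is no differential equation from which to define a geodesic flow. The purpose of this paper is to show that the theory nevertheless holds, and that it can be built from the Wasserstein distance and the heat flow. The results are presented in the next three subsections. For a frequency $k>0$, the inverse of the semiclassical parameter, we write
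\[
U^k_t:=e^{it\Delta/(2k)},\qquad t\in\R,
\]
for the Schr\"odinger group.

\subsection{Wasserstein geodesics and the Schr\"odinger flow}
Let $(\mu_t)_{t\in[0,1]}$ be a $W_2$-geodesic. We call a family $(\varphi_t)_{t\in[0,1]}$ of bounded Borel functions a \emph{family of potentials} for it if, for all $x,y\in X$ and $s<t$,
\begin{equation}\label{eq:pot}
\varphi_t(y)-\varphi_s(x)\le\frac{\di^2(x,y)}{2(t-s)},\qquad
\int\varphi_1\,d\mu_1-\int\varphi_0\,d\mu_0=\frac12W_2^2(\mu_0,\mu_1).
\end{equation}

\begin{theorem}\label{th:wkb}
Let $(X,\di,\mm)$ be an $\RCD(K,\infty)$ space of finite measure. Let $\mu_t=\rho_t\mm$, $t\in[0,1]$, be a $W_2$-geodesic with $\sup_t\|\rho_t\|_{L^\infty}<\infty$, and let $(\varphi_t)$ be a family of potentials for it. Then for all $0\le s<t\le1$
\[
\lim_{R\to\infty}\frac1R\int_0^R\Big\|U^k_{t-s}\big(\sqrt{\rho_s}\,e^{ik\varphi_s}\big)-\sqrt{\rho_t}\,e^{ik\varphi_t}\Big\|_{L^2}^2\,dk=0 .
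\]
\end{theorem}

Any two probability measures with bounded densities and bounded supports are joined by such a geodesic \cite{Raj}, and potentials are given by Kantorovich duality and the Hopf--Lax formula. So, outside a set of frequencies of density zero, a wave follows the optimal transport and is asymptotically not scattered by the singularities of the space. No bound on the dimension is assumed.

The formal relation between the Schr\"odinger equation and the Wasserstein space goes back to Madelung's transform; see von Renesse \cite{vR}. Our proof does not use the equations of that relation. We show that the heat flow, conjugated by the potentials, follows the geodesic in the Hellinger distance. We then pass from real to imaginary time by the Poisson formula.

\subsection{The geodesic flow}
The remaining results are proved under the assumption
\begin{equation}\label{A}\tag{A}
\text{$(X,\di,\mm)$ is a compact $\RCD(K,n)$ space without boundary, $\mm=\mathcal H^n$, $n\ge2$.}
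\end{equation}
This covers compact non-collapsed Ricci limits of closed manifolds, and compact Alexandrov spaces without boundary \cite{Pet}, such as the boundary of any convex body. We may assume $K<0$, and we put
\[
b:=\sqrt{|K|/(n-1)},\qquad \kappa(r):=\Big(\frac{br}{\sinh br}\Big)^{n-1},\qquad Z:=\pi^{n/2}\mm(X).
\]
Let $I$ be a compact interval of length $|I|=\tau>0$. We denote by $\Lambda_I$ the image of the measure
\begin{equation}\label{eq:Lambda}
Z^{-1}\tau^{-n}\kappa(\di(x,y))\,e^{-\di^2(x,y)/\tau^2}\,d\mm(x)\,d\mm(y)
\end{equation}
under the map which sends $(x,y)$ to the minimizing geodesic from $x$ to $y$, parametrized on $I$ with constant speed. This geodesic is unique for almost every pair. A \emph{local geodesic} is a locally minimizing curve with constant speed $v>0$.

\begin{theorem}\label{th:flow}
Assume \eqref{A}. There is exactly one Borel probability measure $\PP$ on $C(\R,X)$ under which the law of $\gamma|_I$ is at least $\Lambda_I$ for every compact interval $I$. Moreover:
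\begin{enumerate}[(i)]
\item $\PP$ is concentrated on local geodesics and is invariant under translation and reversal of time. The law of $\gamma_0$ is $\bar\mm$.
\item The speed $v$ has density proportional to $v^{n-1}e^{-v^2}$ and is independent of the unit speed curve $\gamma(\cdot/v)$. The law $\PP_1$ of the latter is translation invariant.
\item $\PP$ is weakly continuous under Gromov--Hausdorff convergence of spaces satisfying \eqref{A} with fixed $K$ and $n$.
\end{enumerate}
\end{theorem}

We call time translation, with the invariant measure $\PP_1$, the \emph{geodesic flow} of $X$. On a smooth manifold, $\PP$ is the law of $t\mapsto\exp_x(tV)$ with $x$ uniform and $V$ Gaussian, since that law has the defining property by Bishop's comparison. Thus $\PP_1$ is the Liouville measure.

For Alexandrov spaces, Kapovitch, Lytchak and Petrunin \cite{KLP} constructed the flow assuming that the metric measure boundary vanishes. Bru\`e, Mondino and Semola \cite{BMS} proved this vanishing for all spaces satisfying \eqref{A}. Our construction is based on the idea of \cite{KLP} and on the theorem of \cite{BMS}. It replaces the differentiable structure of Alexandrov spaces by the monotonicity of $\Lambda_I$ in $I$.

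\subsection{Equidistribution of eigenfunctions}
Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of $-\Delta$, and let $(\phi_j)$ be any orthonormal basis of corresponding real eigenfunctions. We regard $a\in C(X)$ as a multiplication operator and set $a^k(t):=U^k_{-t}\,a\,U^k_t$. The following is our main result, an averaged form of Egorov's theorem.

\begin{theorem}\label{th:egorov}
Assume \eqref{A}. For all $a_1,\dots,a_r\in C(X)$ and all $t_1,\dots,t_r\in\R$, in any order,
\[
\lim_{k\to\infty}\frac{\Tr\big(a_1^k(t_1)\cdots a_r^k(t_r)\,e^{\Delta/k^2}\big)}{\Tr e^{\Delta/k^2}}
=\int a_1(\gamma_{t_1})\cdots a_r(\gamma_{t_r})\,d\PP(\gamma).
\]
\end{theorem}

Let $\Pi a\in L^2(\PP_1)$ be the orthogonal projection of $\gamma\mapsto a(\gamma_0)$ onto the functions invariant under the flow, and let $\bar a:=\int a\,d\bar\mm$.

\begin{theorem}\label{th:qe}
Assume \eqref{A}. For every $a\in C(X)$
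\begin{equation}\label{eq:var}
\limsup_{N\to\infty}\frac1N\sum_{j<N}\Big|\int a\,\phi_j^2\,d\mm-\bar a\Big|^2\le C(n)\,\|\Pi a-\bar a\|^2_{L^2(\PP_1)}.
\end{equation}
If the geodesic flow is ergodic, there is a set of indices of density one along which $W_p(\phi_j^2\mm,\bar\mm)\to0$ for every $p\in[1,\infty)$.
\end{theorem}

To our knowledge, earlier non-smooth versions of these theorems all rely on coordinates. G\'erard and Leichtnam \cite{GL} proved quantum ergodicity for convex domains with $W^{2,\infty}$ boundary, and Zelditch and Zworski \cite{ZZ} for piecewise smooth billiards. Related propagation results are known for rough potentials \cite{AFFGP} and for $C^1$ metrics \cite{BDL}.

Theorem \ref{th:qe} gives new information already for Euclidean domains. The double of a bounded convex domain $\Omega\subset\R^n$ satisfies \eqref{A}. By the \emph{billiard flow} of $\Omega$ we mean the projection to $\overline\Omega$ of the geodesic flow of the double.

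\begin{corollary}\label{cor:convex}
Let $\Omega\subset\R^n$ be a bounded convex domain, with no assumption on its boundary. Let $(u_j)$ be an orthonormal basis of real Dirichlet, or Neumann, eigenfunctions, ordered by eigenvalue. If the billiard flow is ergodic, then $u_j^2\,dx\rightharpoonup dx/|\Omega|$ along a subsequence of density one. For $n=2$, this conclusion holds for a residual set of convex domains with respect to the Hausdorff distance.
\end{corollary}

The boundary of a typical convex domain is strictly convex, with curvature zero almost everywhere \cite{Zam}. Such a domain is covered neither by \cite{GL} nor by \cite{ZZ}.

We do not know whether the average over $k$ in Theorem \ref{th:wkb} can be removed. We make no claim about exceptional subsequences of eigenfunctions, nor about the geodesic flow of collapsed spaces.

\section{Preliminaries}
All spaces are complete and separable, $\mm$ is finite and has full support, and $|\nabla f|$ is the minimal weak upper gradient. We refer to \cite{AGS2} for the $\RCD(K,\infty)$ condition. The heat semigroup $H_z=e^{z\Delta}$ is defined on complex $L^2(X)$ for $\Re z\ge0$ by the spectral theorem, so that $U^k_t=H_{it/(2k)}$. Its action on measures is $H_t^*(\rho\mm)=(H_t\rho)\mm$. The entropy $\Ent(\rho\mm)=\int\rho\log\rho\,d\mm$ is lower semicontinuous with respect to $W_2$.

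\subsection{Wasserstein distance and heat flow}
Let $X$ be an $\RCD(K,\infty)$ space. For a bounded function $\alpha$, put $Q_t\alpha(y):=\inf_x\{\alpha(x)+\di^2(x,y)/(2t)\}\le\alpha(y)$. This function of $(t,y)$ is Lipschitz on $[\delta,\infty)\times X$ for every $\delta>0$, and by \cite[Section 3]{AGS1}
\begin{equation}\label{eq:HJ}
\partial_tQ_t\alpha+\tfrac12|\nabla Q_t\alpha|^2\le0\qquad\text{a.e.}
\end{equation}
The heat flow satisfies the evolution variational inequality \cite{AGS2}
\[
\tfrac12\tfrac{d}{dt}W_2^2(H_t^*\mu,\nu)+\tfrac K2W_2^2(H_t^*\mu,\nu)\le\Ent(\nu)-\Ent(H_t^*\mu).
\]
Hence, for $\mu,\nu\in\mathcal P_2(X)$ of finite entropy, as $\varepsilon\downarrow0$,
\begin{equation}\label{eq:evi}
W_2^2(H^*_\varepsilon\mu,\nu)\le(1+|K|\varepsilon)W_2^2(\mu,\nu)+2\varepsilon\big(\Ent(\nu)-\Ent(\mu)\big)+o(\varepsilon).
\end{equation}
We also use Wang's log-Harnack inequality \cite[Lemma 4.6]{AGS3}, integrated against an optimal plan. If $f$ is a bounded Borel function with $\inf f>0$, then
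\begin{equation}\label{eq:logH}
\int\log H_\varepsilon f\,d\nu\ge\int\log f\,dH^*_\varepsilon\mu-\frac{W_2^2(\mu,\nu)}{2R_K(\varepsilon)},\qquad R_K(\varepsilon):=2\int_0^\varepsilon e^{2Kr}dr .
\end{equation}

\subsection{Non-collapsed spaces}
Now assume \eqref{A}; see \cite{DPG} for these spaces. The absence of boundary means that no tangent cone is a Euclidean half-space. Constants $C$ may depend on $X$.

Geodesics do not branch, by a theorem of Deng \cite{Deng}. Hence a local geodesic is determined by its restriction to any non-degenerate subinterval. For every $x$ and a.e. $y$ there is a unique minimizing geodesic $\gamma^{xy}:[0,1]\to X$ from $x$ to $y$ \cite{GRS}. The measure contraction property \cite{Sturm} can be written as
\begin{equation}\label{eq:mcp}
(y\mapsto\gamma^{xy}_r)_\sharp\big(\kappa(\di(x,\cdot))\,\mm\big)\le r^{-n}\kappa(\di(x,\cdot))\,\mm,\qquad 0<r<1.
\end{equation}
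We have $C^{-1}r^n\le\mm(B_r(x))\le Cr^n$ for $r\le\operatorname{diam}X$. Write $\mm(B_r(x))=\omega_nr^n(1+e(x,r))$. The main theorem of \cite{BMS} gives
\begin{equation}\label{eq:bms}
\int_X|e(x,r)|\,d\mm(x)=o(r)\qquad\text{as }r\downarrow0 .
\end{equation}

Let $p_z$ be the kernel of $H_z$ for $\Re z>0$. By \cite{AHT}, as $t\downarrow0$,
\begin{equation}\label{eq:weyl}
(4\pi t)^{n/2}p_t(x,x)\to1\ \text{ for a.e. }x,\qquad(4\pi t)^{n/2}\Tr H_t\to\mm(X).
\end{equation}
The Harnack inequality \cite{GM,Jiang} implies that, for $0<s<t\le1$,
\[
p_s(x,x)\le e^{Ct}(t/s)^{n/2}\exp\Big(\frac{(1+Ct)\di^2(x,y)}{4(t-s)}\Big)p_t(x,y).
\]
Letting $s\downarrow0$ gives the first inequality below, and the second is the Gaussian upper bound of \cite{JLZ}. For $t\le1$, $\delta>0$ and a.e. $(x,y)$,
\begin{equation}\label{eq:gauss}
e^{-C(t+\di^2(x,y))}\le(4\pi t)^{n/2}e^{\di^2(x,y)/(4t)}p_t(x,y)\le C_\delta\,e^{\delta/t}.
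\end{equation}

\section{Wasserstein geodesics as semiclassical limits}
In this section we work under the hypotheses of Theorem \ref{th:wkb}. For $s<t$ and $w\ne0$ with $\Re w\ge0$, define
\[
T_{s,t}(w):=e^{w\varphi_t}\,H_{(t-s)/(2w)}\,e^{-w\varphi_s}.
\]
We begin with a version of Davies' weighted estimate \cite{Dav}.

\begin{lemma}\label{lem:contr}
The operator $T_{s,t}(w)$ is a contraction of $L^2(X)$.
\end{lemma}
\begin{proof}
It is unitary if $\xi:=\Re w=0$, so let $\xi>0$. Put $u_r:=H_{r/(2w)}u_0$ and $\alpha_r:=Q_r\varphi_s$. An integration by parts and \eqref{eq:HJ} give, for a.e. $r>0$,
\begin{align*}
\frac{d}{dr}\int e^{2\xi\alpha_r}|u_r|^2d\mm
&=\int e^{2\xi\alpha_r}\Big(2\xi\,\partial_r\alpha_r|u_r|^2-\frac{\xi}{|w|^2}|\nabla u_r|^2-\Re\Big(\frac{2\xi}{w}\,\bar u_r\nabla\alpha_r\cdot\nabla u_r\Big)\Big)d\mm\\
&\le-\xi\int e^{2\xi\alpha_r}\Big(|\nabla\alpha_r||u_r|-\frac{|\nabla u_r|}{|w|}\Big)^2d\mm\le0 .
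\end{align*}
Since $\varphi_t\le\alpha_{t-s}$ and $\alpha_\delta\le\varphi_s$, we get $\|e^{\xi\varphi_t}u_{t-s}\|_{L^2}\le\|e^{\xi\varphi_s}u_\delta\|_{L^2}$ for small $\delta>0$. Now let $\delta\downarrow0$.
\end{proof}

The curvature bound enters through the next proposition, which shows that this estimate is asymptotically attained on the real axis. It is close in spirit to the expansion of the entropic transport cost in \cite{ADPZ,EMR}.

\begin{proposition}\label{pr:real}
For $0\le s<t\le1$ we have $T_{s,t}(\xi)\sqrt{\rho_s}\to\sqrt{\rho_t}$ in $L^2(X)$ as $\xi\to+\infty$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:contr}, the claim is equivalent to
\begin{equation}\label{eq:aff}
\liminf_{\xi\to\infty}\,\langle T_{s,t}(\xi)\sqrt{\rho_s},\sqrt{\rho_t}\rangle\ge1.
\end{equation}
Write $W:=W_2(\mu_0,\mu_1)$ and $E(r):=\Ent(\mu_r)$. The inequality in \eqref{eq:pot} gives ``$\le$'' in
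\begin{equation}\label{eq:calib}
\int\varphi_{r'}\,d\mu_{r'}-\int\varphi_r\,d\mu_r=\tfrac12(r'-r)W^2,\qquad r<r'.
\end{equation}
Equality follows by adding over $[0,r]$, $[r,r']$ and $[r',1]$.

\smallskip
\emph{Step 1: iterating the log-Harnack inequality.}
Suppose $s>0$. Fix an integer $N\ge1$ and put
\[
\tau:=\frac{t-s}{N},\qquad t_j:=s+j\tau,\qquad\varepsilon:=\frac{\tau}{2\xi}.
\]
The terms $o(1)$ refer to $\xi\to\infty$ with $N$ fixed, and $C$ does not depend on $N$ or $\xi$. Set $\nu_j:=H^*_\varepsilon\mu_{t_j}$ for $0\le j<N$, and $\nu_N:=\mu_t$. Set also
\[
g:=\sqrt{H_\varepsilon\rho_s+\varepsilon},\qquad f_j:=H_{j\varepsilon}(g\,e^{-\xi\varphi_s}).
\]
By \eqref{eq:logH},
\[
\int\log f_{j+1}\,d\nu_{j+1}\ge\int\log f_j\,d\nu_j-\frac{W_2^2(\mu_{t_j},\nu_{j+1})}{2R_K(\varepsilon)} .
\]
We have $1/(2R_K(\varepsilon))=1/(4\varepsilon)-K/4+o(1)$. Therefore, by \eqref{eq:evi}, the last quotient is at most
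\[
\tfrac12\xi\tau W^2+\tfrac12\big(E(t_j)-E(t_{j+1})\big)+C\tau^2+o(1)
\]
if $j<N-1$. If $j=N-1$, the same bound holds without the entropy term. Summing over $j$,
\begin{equation}\label{eq:chain}
\int\log f_N\,d\mu_t\ge\int\log f_0\,d\nu_0-\tfrac12\xi(t-s)W^2-\tfrac12\big(E(s)-E(t-\tau)\big)-C\tau+o(1).
\end{equation}

\emph{Step 2: the two ends of the chain.}
By \eqref{eq:pot}, \eqref{eq:evi} and \eqref{eq:calib},
\[
\int\varphi_s\,d\nu_0\le\int\varphi_0\,d\mu_0+\frac{W_2^2(\nu_0,\mu_0)}{2s}\le\int\varphi_s\,d\mu_s+C\varepsilon+o(\varepsilon).
\]
Moreover $\int\log g\,d\nu_0\ge\frac12\Ent(\nu_0)\ge\frac12E(s)+o(1)$. As $\xi\varepsilon=\tau/2$, we obtain
\[
\int\log f_0\,d\nu_0\ge\tfrac12E(s)-\xi\int\varphi_s\,d\mu_s-C\tau+o(1).
\]
At the other end, $T_{s,t}(\xi)g=e^{\xi\varphi_t}f_N$. Jensen's inequality for $\mu_t$ gives
\[
\log\langle T_{s,t}(\xi)g,\sqrt{\rho_t}\rangle\ge\xi\int\varphi_t\,d\mu_t+\int\log f_N\,d\mu_t-\tfrac12E(t).
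\]
We insert \eqref{eq:chain}. The terms containing $\xi$ cancel by \eqref{eq:calib}, and we are left with
\[
\log\langle T_{s,t}(\xi)g,\sqrt{\rho_t}\rangle\ge\tfrac12\big(E(t-\tau)-E(t)\big)-C\tau+o(1).
\]
As $\xi\to\infty$ we have $g\to\sqrt{\rho_s}$ in $L^2$, so Lemma \ref{lem:contr} allows us to replace $g$ by $\sqrt{\rho_s}$. Letting $N\to\infty$ and using the lower semicontinuity of $E$, we get \eqref{eq:aff}.

\smallskip
\emph{Step 3: the case $s=0$.}
The reversed geodesic has potentials $-\varphi_{1-r}$, and its operators are the adjoints of the original ones. This gives \eqref{eq:aff} for $s=0$ and $t<1$. Finally, $T_{0,1}=T_{1/2,1}T_{0,1/2}$.
\end{proof}

Write $P_R(k):=R/(\pi(R^2+k^2))$ for the Poisson kernel. For every function $D\ge0$,
\begin{equation}\label{eq:poisson}
\frac1R\int_0^RD(k)\,dk\le2\pi\int_\R D(k)P_R(k)\,dk .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:wkb}]
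The function $F(w):=\langle T_{s,t}(w)\sqrt{\rho_s},\sqrt{\rho_t}\rangle$ is holomorphic on $\{\Re w>0\}$. It is continuous up to the imaginary axis away from $0$, and $|F|\le1$. The squared norm in the statement equals $D(k):=2-2\Re F(-ik)$. By the Poisson formula and Proposition \ref{pr:real},
\[
\int_\R D(k)P_R(k)\,dk=2-2F(R)\to0 .
\]
We conclude by \eqref{eq:poisson}.
\end{proof}

Rescaling $t$, $\varphi_t$ and $k$, we see that the theorem holds on any compact time interval.

\section{Construction of the geodesic flow}
From now on we assume \eqref{A}. Let $\eta(\tau)$ be one minus the total mass of $\Lambda_I$, where $|I|=\tau$.

\begin{lemma}\label{lem:mono}
If $J\subset I$, the image of $\Lambda_I$ under restriction to $J$ is at most $\Lambda_J$. The function $\eta$ is non-negative and non-decreasing, and $\eta(\tau)=o(\tau)$ as $\tau\downarrow0$.
\end{lemma}
\begin{proof}
Restriction preserves the speed, and hence the Gaussian factor in \eqref{eq:Lambda}. If $I$ and $J$ share an endpoint, the first claim is therefore \eqref{eq:mcp} with $r=|J|/|I|$, integrated in $x$. The general case follows in two steps. In particular $\eta$ is non-decreasing. Next,
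\begin{equation}\label{eq:mass}
\tau^{-n}\int e^{-\di^2(x,y)/\tau^2}d\mm(y)=\pi^{n/2}+2\omega_n\int_0^\infty u^{n+1}e^{-u^2}e(x,\tau u)\,du .
\end{equation}
By \eqref{eq:bms} and dominated convergence, the last term is $o(\tau)$ in $L^1(X)$. The factor $\kappa(r)=1+O(r^2)$ contributes $O(\tau^2)$. Thus $\eta(\tau)=o(\tau)$, and $\eta\ge0$ by monotonicity.
\end{proof}

Let $\GG\subset C(\R,X)$ be the Borel set of local geodesics. Restriction to any non-degenerate interval is injective on $\GG$. By the Lusin--Souslin theorem it is a Borel isomorphism onto its image.

\begin{proof}[Proof of Theorem \ref{th:flow}]
We divide the proof into three steps.

\smallskip
\emph{Step 1: almost every geodesic extends for all times.}
Fix $I$ and $T>\max I$. Let $J_0$ be the final subinterval of $I$ of length $\tau$, and put $J_j:=J_0+j\tau$ and $L_j:=J_j\cup J_{j+1}$. Let $B_j$ be the set of minimizing geodesics on $J_j$ which cannot be continued as local geodesics up to time $T$.

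If $\gamma$ is minimizing on $L_j$ and $\gamma|_{J_j}\in B_j$, then $\gamma|_{J_{j+1}}\in B_{j+1}$. By Lemma \ref{lem:mono}, the restriction of $\Lambda_{L_j}$ to $J_j$ is at most $\Lambda_{J_j}$ and misses at most $\eta(2\tau)$ of its mass. Hence
\[
\Lambda_{J_j}(B_j)\le\Lambda_{L_j}\{\gamma|_{J_j}\in B_j\}+\eta(2\tau)\le\Lambda_{J_{j+1}}(B_{j+1})+\eta(2\tau).
\]
The set $B_j$ is empty after $O(1/\tau)$ steps. So the geodesics on $I$ which cannot be continued up to $T$ have $\Lambda_I$-measure at most $\Lambda_{J_0}(B_0)=O(\eta(2\tau)/\tau)$. Letting $\tau\downarrow0$, this measure is zero.

The same holds backwards in time. We can thus regard $\Lambda_I$ as a measure on $\GG$, and then $\Lambda_I\le\Lambda_J$ whenever $J\subset I$.

\smallskip
\emph{Step 2: existence and uniqueness.}
Let $\PP$ be the increasing limit of $\Lambda_{[0,\tau]}$ as $\tau\downarrow0$. It is a probability measure on $\GG$. If two intervals of length $\tau$ intersect, comparison with their union shows that their measures differ by at most $2\eta(2\tau)$ in total variation. Given $I$, choose $J\subset I$ of length $\tau$ and join it to $[0,\tau]$ by a chain of $O(1/\tau)$ such intervals. Then $\Lambda_I\le\Lambda_J$ and
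\[
\|\Lambda_J-\Lambda_{[0,\tau]}\|=O(\eta(2\tau)/\tau)\to0 .
\]
Therefore $\Lambda_I\le\PP$.

Let $\PP'$ be another measure with the defining property. Under $\PP'$, the curve $\gamma|_I$ fails to be a non-constant minimizing geodesic with probability at most $\eta(|I|)$. Cover $[-T,T]$ by $O(1/\tau)$ overlapping intervals of length $\tau$, and let $\tau\downarrow0$. This shows that $\PP'(\GG)=1$. Then $\PP$ and $\PP'$ both dominate $\Lambda_{[0,\tau]}$ on $\GG$, so $\|\PP-\PP'\|\le2\eta(\tau)\to0$.

\smallskip
\emph{Step 3: properties.}
Invariance under translation and reversal follows from uniqueness. The law of $\gamma_0$ is $\bar\mm$ by \eqref{eq:mass}. This proves (i).

The map $\gamma\mapsto\gamma(c\,\cdot)$ sends $e^{v^2}\Lambda_{cI}$ to $c^{-n}e^{v^2}\Lambda_I$, hence it sends $e^{v^2}\PP$ to $c^{-n}e^{v^2}\PP$. In the coordinates $(\gamma(\cdot/v),v)$, the measure $e^{v^2}\PP$ is therefore a multiple of $\PP_1\otimes v^{n-1}dv$. Translation by $t$ acts on the first coordinate as translation by $vt$. So $\PP_1$ is invariant under almost every translation, and by continuity under all of them. This proves (ii).

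For (iii), let $X_i\to X$ inside a common compact metric space. Then $\mm_i\rightharpoonup\mm$ by \cite{DPG}. The measures $\Lambda_I^{X_i}$ are tight. Any limit is concentrated on minimizing geodesics of $X$ and has endpoint law \eqref{eq:Lambda}, so it equals $\Lambda_I^X$. The measures $\PP^{X_i}$ are tight because the law of the speed is fixed. Any limit has the defining property of $\PP^X$, and we conclude by uniqueness.
\end{proof}

\section{Proof of the averaged Egorov theorem}
We associate a Hilbert--Schmidt operator to each function on $\GG$, using the optical kernel over a time interval $I$. Theorem \ref{th:wkb} will show that the result is asymptotically independent of $I$.

Let $I=[s,t]$ and $M_I:=\{d\Lambda_I/d\PP>0\}$. Up to null sets,
\[
M_I\subset M_J\quad\text{for }J\subset I,\qquad\PP(\GG\setminus M_I)\le\eta(|I|).
\]
The restriction of $\PP$ to $M_I$ is equivalent to $\Lambda_I$. Hence $\gamma\mapsto(\gamma_t,\gamma_s)$ is essentially injective on $M_I$, and it sends $\PP|_{M_I}$ to a measure $\Theta_I\,\mm\otimes\mm$ with $\Theta_I>0$. For $\sigma\in L^2(\PP)$ define $V_I\sigma\in L^2(X\times X)$ by
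\[
V_I\sigma(\gamma_t,\gamma_s):=\sigma(\gamma)\sqrt{\Theta_I(\gamma_t,\gamma_s)},\qquad\gamma\in M_I .
\]
Let $A_I^k\sigma$ be the operator with kernel $e^{ik\di^2(x,y)/(2|I|)}V_I\sigma(x,y)$, and put
\[
\Op^k_I\sigma:=U^k_{-t}\,(A^k_I\sigma)\,U^k_s .
\]
This is linear in $\sigma$. Directly from the definition, with $t=\max I$,
\begin{equation}\label{eq:algebra}
\langle\Op^k_I\sigma,\Op^k_I\sigma'\rangle_\HS=\int_{M_I}\sigma\,\overline{\sigma'}\,d\PP,\qquad
a^k(t)\Op^k_I\sigma=\Op^k_I\big(a(\gamma_t)\,\sigma\big).
\end{equation}
For a family $B=(B^k)_{k>0}$ of operators we use the seminorm
\[
\|B\|_*^2:=\limsup_{R\to\infty}\frac1R\int_0^R\|B^k\|_\HS^2\,dk .
\]

\begin{lemma}\label{lem:nest}
If $J\subset I$ and $\sigma\in L^2(\PP)$ vanishes outside $M_I$, then $\|\Op_I\sigma-\Op_J\sigma\|_*=0$.
\end{lemma}
\begin{proof}
It suffices to treat intervals which share an endpoint. By linearity and density, we may assume that $\sigma\ge0$ and $\sigma^2\PP\le C\Lambda_I$.

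Suppose first that the left endpoint is shared. After a translation, $I=[0,t]$ and $J=[0,t']$. Disintegrate $\sigma^2\PP=\int\pi_y\,d\mm(y)$ according to $\gamma_0=y$. For a.e. $y$, the measure $\pi_y$ is concentrated on curves which start at $y$ and are minimizing on $I$. Let $\rho^y_r\mm$ be its image under $\gamma\mapsto\gamma_r$. The density $\rho_t^y$ is bounded, so by \eqref{eq:mcp} the densities $\rho^y_r$ are uniformly bounded for $r\in[t',t]$. By the definition of $V_I$ and $V_J$,
\[
\sqrt{\rho^y_t}=V_I\sigma(\cdot,y),\qquad\sqrt{\rho^y_{t'}}=V_J\sigma(\cdot,y).
\]

The functions $\varphi_r:=\di^2(\cdot,y)/(2r)$, $r\in[t',t]$, satisfy the inequality in \eqref{eq:pot}, with equality along $\pi_y$-a.e. curve. Thus, if $\pi_y\neq0$, the normalized curve $r\mapsto\rho_r^y\mm$ is a $W_2$-geodesic with these potentials. Theorem \ref{th:wkb} gives
\[
\frac1R\int_0^R\Big\|U^k_{t-t'}\Big(\sqrt{\rho^y_{t'}}\,e^{ik\varphi_{t'}}\Big)-\sqrt{\rho^y_t}\,e^{ik\varphi_t}\Big\|_{L^2}^2dk\to0 .
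\]
The function inside the norm is the kernel of $U^k_{t-t'}A^k_J\sigma-A^k_I\sigma$ evaluated at $(\cdot,y)$. The whole expression is at most $4\pi_y(\GG)$, so we may integrate in $y$ by dominated convergence. This proves the claim.

If $I=[s,t]$ and $J=[s',t]$, we must compare $(A^k_J\sigma)U^k_{s'-s}$ with $A^k_I\sigma$. The operators $U^k_r$ are equal to their transposes, and transposing $A^k_I\sigma$ amounts to reversing time. So this case reduces to the first.
\end{proof}

\begin{lemma}\label{lem:move}
Let $I,J\subset[-T,T]$ have the same length $\tau$, and let $\sigma\in L^\infty(\PP)$. Then
\[
\|\Op_I\sigma-\Op_J\sigma\|_*\le C\sqrt T\,\|\sigma\|_{L^\infty}\sqrt{\eta(2\tau)/\tau}.
\]
\end{lemma}
\begin{proof}
Choose intervals $I=I_0,\dots,I_N=J$ of length $\tau$, with $N\le CT/\tau$, such that consecutive ones intersect. Let $L_j:=I_j\cup I_{j+1}$, and let $\sigma'$ be $\sigma$ multiplied by the indicator of $\bigcap_jM_{L_j}$. By Lemma \ref{lem:nest}, the families $\Op_{I_j}\sigma'$, $\Op_{L_j}\sigma'$ and $\Op_{I_{j+1}}\sigma'$ are at distance zero from each other. Hence $\|\Op_I\sigma'-\Op_J\sigma'\|_*=0$. It remains to use \eqref{eq:algebra} and the bound $\|\sigma-\sigma'\|^2_{L^2}\le\|\sigma\|^2_{L^\infty}N\eta(2\tau)$.
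\end{proof}

We next identify the operator associated with the constant function. Put
\[
S^k:=e^{i\pi n/4}\,\frac{H_{1/(2k^2)}}{\|H_{1/(2k^2)}\|_\HS}.
\]
The use of the Phragm\'en--Lindel\"of principle for complex-time heat kernels in the following proof is borrowed from \cite{Dav,CS}.

\begin{lemma}\label{lem:one}
We have $\|\Op_{[0,\tau]}1-S\|_*\to0$ as $\tau\downarrow0$.
\end{lemma}
\begin{proof}
We identify operators with their kernels, and $\|\cdot\|$ denotes the norm of $L^2(X\times X)$. Let $\tau\le1$ and
\[
\Gamma:=Z^{-1/2}\tau^{-n/2}e^{-\di^2/(2\tau^2)}.
\]
By \eqref{eq:mass}, $\|\Gamma\|\to1$ as $\tau\downarrow0$, and we also have $\|\di\,\Gamma\|=O(\tau)$. The density $\Theta_{[0,\tau]}$ is at least $\kappa(\di)\Gamma^2$, and their integrals differ by at most $\eta(\tau)$. Hence $\|V_{[0,\tau]}1-\Gamma\|\to0$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
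\big\|e^{ik\di^2/(2\tau)}\Gamma-U^k_\tau S^k\big\|_*\to0\qquad\text{as }\tau\downarrow0 .
\end{equation}
Fix $\tau$. On the half-plane $\Re w\ge\tau^{-2}$ consider the holomorphic functions
\[
G(w):=(2\pi/w)^{n/2}e^{w\di^2/2}\,p_{1/(2w)}\in L^2(X\times X),\qquad F(w):=\iint G(w)\,\Gamma^2\,d\mm\,d\mm .
\]

\emph{Step 1: $F$ is bounded.}
By \eqref{eq:weyl},
\[
\|p_{1/(2w)}\|^2=\Tr H_{\Re w/|w|^2}\le C|w|^n .
\]
So $\|G(w)\|\le Ce^{C\Re w}$. In particular $F$ is of exponential type and is bounded on the boundary line. By \eqref{eq:gauss}, $F(w)e^{-\delta w}$ is bounded on the real half-line for every $\delta>0$. The Phragm\'en--Lindel\"of principle in the two quadrants shows that $F(w)e^{-\delta w}$ is bounded on the half-plane. It is then bounded by its supremum on the boundary line. Letting $\delta\downarrow0$, we see that $F$ is bounded.

\smallskip
\emph{Step 2: boundary values.}
Let $w_k:=\tau^{-2}-ik/\tau$. As $k\to+\infty$,
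\[
\frac1{2w_k}=\frac1{2k^2}+\frac{i\tau}{2k}+O(k^{-3}),\qquad\Big(\frac{2\pi}{w_k}\Big)^{n/2}\sim e^{i\pi n/4}\Big(\frac{2\pi\tau}{k}\Big)^{n/2}.
\]
By \eqref{eq:weyl}, $\|H_{1/(2k^2)}\|_\HS^2\sim Z(k/2\pi)^n$. The error $O(k^{-3})$ in the time changes the heat operator by a quantity whose squared norm is at most
\[
Ck^{-6}\sum_j\lambda_j^2e^{-\lambda_j/(2k^2)}=O(k^{n-2}).
\]
Since $e^{ik\di^2/(2\tau)}G(w_k)\Gamma=Z^{-1/2}\tau^{-n/2}(2\pi/w_k)^{n/2}p_{1/(2w_k)}$, it follows that
\begin{equation}\label{eq:bdry}
\big\|e^{ik\di^2/(2\tau)}G(w_k)\Gamma-U^k_\tau S^k\big\|\to0\qquad\text{as }k\to+\infty .
\end{equation}
In particular $\|G(w_k)\Gamma\|\to1$. By conjugation, this limit also holds as $k\to-\infty$.

\smallskip
\emph{Step 3: conclusion.}
Let
\[
D(k):=\|(G(w_k)-1)\Gamma\|^2=\|G(w_k)\Gamma\|^2+\|\Gamma\|^2-2\Re F(w_k).
\]
By Step 1 the Poisson formula applies to $F$. Using Step 2 and the lower bound in \eqref{eq:gauss},
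\begin{align*}
\limsup_{R\to\infty}\int_\R D(k)P_R(k)\,dk&=1+\|\Gamma\|^2-2\liminf_{R\to\infty}F(\tau^{-2}+R/\tau)\\
&\le1+\|\Gamma\|^2-2\iint e^{-C\di^2}\Gamma^2\,d\mm\,d\mm .
\end{align*}
Here $C$ does not depend on $\tau$, so the right hand side tends to zero as $\tau\downarrow0$. Now \eqref{eq:goal} follows from \eqref{eq:poisson} and \eqref{eq:bdry}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:egorov}]
By uniform approximation we may assume that the functions $a_l$ are Lipschitz. Put
\[
B^k:=a_1^k(t_1)\cdots a^k_r(t_r),\qquad\sigma(\gamma):=a_1(\gamma_{t_1})\cdots a_r(\gamma_{t_r}),\qquad q_j(k):=\frac{e^{-\lambda_j/k^2}}{\Tr H_{1/k^2}} .
\]
The quotient in the statement is
\[
c(k):=\langle B^kS^k,S^k\rangle_\HS=\sum_jq_j(k)\langle B^k\phi_j,\phi_j\rangle .
\]

\emph{Step 1: convergence in the mean.}
Let $\sigma'\in L^\infty(\PP)$, $a\in C(X)$ and $t\in\R$. We use Lemma \ref{lem:move} to pass from $[0,\tau]$ to $[t-\tau,t]$, apply \eqref{eq:algebra}, and pass back. This gives
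\[
\big\|a^k(t)\Op^k_{[0,\tau]}\sigma'-\Op^k_{[0,\tau]}(a(\gamma_t)\sigma')\big\|_*\to0\qquad\text{as }\tau\downarrow0 .
\]
Starting from Lemma \ref{lem:one} and applying this $r$ times, we find $\|BS-\Op_{[0,\tau]}\sigma\|_*\to0$. Take the scalar product with $S$, and use Lemma \ref{lem:one} and \eqref{eq:algebra} again. Since $\PP(M_{[0,\tau]})\to1$, we obtain
\begin{equation}\label{eq:mean}
\lim_{R\to\infty}\frac1R\int_0^R\Big|c(k)-\int\sigma\,d\PP\Big|\,dk=0 .
\end{equation}

\emph{Step 2: removing the mean.}
For $k\ge1$ let $\|u\|_k^2:=\|u\|_{L^2}^2+k^{-2}\||\nabla u|\|_{L^2}^2$. The operators $U^k_t$ preserve this norm. Multiplication by a Lipschitz function $a$ is bounded for it, uniformly in $k$. Writing $u_t=U^k_tu$ and $u'_t=U^k_tu'$, we have
\[
\Big|\frac d{dt}\langle a^k(t)u,u'\rangle\Big|=\frac1{2k}\Big|\int\big(u_t\nabla a\cdot\nabla\bar u'_t-\bar u'_t\nabla a\cdot\nabla u_t\big)d\mm\Big|\le\mathrm{Lip}(a)\|u\|_k\|u'\|_k .
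\]
Hence $\langle B^k\phi_j,\phi_j\rangle$ is Lipschitz in $(t_1,\dots,t_r)$, with constant $C(1+\lambda_j/k^2)$. By \eqref{eq:weyl}, $\sum_jq_j(k)\lambda_j/k^2\le C$, and this also gives $\sum_j|k\,q_j'(k)|\le C$. Since $U^{k'}_t=U^k_{tk/k'}$, we deduce that
\[
|c(k')-c(k)|\le C\varepsilon\qquad\text{for }1\le k\le k'\le(1+\varepsilon)k .
\]
Average over $k'$ in this range and use \eqref{eq:mean}. We get $\limsup_{k\to\infty}|c(k)-\int\sigma\,d\PP|\le C\varepsilon$ for every $\varepsilon>0$.
\end{proof}

\section{Equidistribution of eigenfunctions}
With Theorem \ref{th:egorov} at hand, the classical time-averaging argument of \cite{Shn,Zel,CdV} applies.

\begin{proof}[Proof of Theorem \ref{th:qe}]
We may assume that $a$ is real and $\bar a=0$. Let $a_T^k:=\frac1T\int_0^Ta^k(t)\,dt$. Since $\phi_j$ is an eigenfunction, $\langle a_T^k\phi_j,\phi_j\rangle=\int a\phi_j^2\,d\mm$. Thus
\[
\sum_jq_j(k)\Big|\int a\phi_j^2\,d\mm\Big|^2\le\sum_jq_j(k)\|a^k_T\phi_j\|_{L^2}^2=\frac1{T^2}\int_0^T\!\!\int_0^T\frac{\Tr\big(a^k(s)a^k(t)H_{1/k^2}\big)}{\Tr H_{1/k^2}}\,ds\,dt .
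\]
By Theorem \ref{th:egorov} and dominated convergence, as $k\to\infty$ the right hand side tends to
\begin{equation}\label{eq:avg}
\int\Big|\frac1T\int_0^Ta(\gamma_t)\,dt\Big|^2d\PP(\gamma).
\end{equation}
By Theorem \ref{th:flow}(ii) and the mean ergodic theorem, \eqref{eq:avg} is at least $\|\Pi a\|^2_{L^2(\PP_1)}$ and converges to this value as $T\to\infty$.

Now take $k^2=\lambda_N$. By Weyl's law, which follows from \eqref{eq:weyl}, we have $q_j(k)\ge1/(C(n)N)$ for all $j<N$ when $N$ is large. This proves \eqref{eq:var}.

If the flow is ergodic, the right hand side of \eqref{eq:var} vanishes for every $a$. A diagonal argument over a countable dense subset of $C(X)$ gives a set of indices of density one along which $\phi_j^2\mm\rightharpoonup\bar\mm$. Since $X$ is compact, the convergence holds in $W_p$ for every finite $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
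The double $X_\Omega$ is an Alexandrov space of non-negative curvature without boundary, so it satisfies \eqref{A} by \cite{Pet}. Let $\mathsf p:X_\Omega\to\overline\Omega$ be the projection. Sobolev functions on $X_\Omega$ are pairs of functions in $H^1(\Omega)$ with the same trace. Therefore the even extensions of the Neumann eigenfunctions and the odd extensions of the Dirichlet eigenfunctions, divided by $\sqrt2$, form an orthonormal basis of eigenfunctions of $X_\Omega$. By Weyl's law, each of the two families has density $1/2$ in this basis.

Applying \eqref{eq:var} to $a\circ\mathsf p$, we obtain the desired equidistribution provided that
\begin{equation}\label{eq:cond}
\Pi(a\circ\mathsf p)=\bar a_\Omega:=\frac1{|\Omega|}\int_\Omega a\,dx\qquad\text{for every }a\in C_c(\R^n).
\end{equation}
Time averages of $a\circ\mathsf p$ depend only on the projected curve. So \eqref{eq:cond} holds if the billiard flow is ergodic.

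For $n=2$ we use a category argument, of a kind which is classical for billiards (compare \cite{Gru}). Points $x,y$ on opposite sheets of $X_\Omega$ are at distance $\min_{z\in\partial\Omega}(|x-z|+|z-y|)$. Hence Hausdorff convergence of domains gives Gromov--Hausdorff convergence of their doubles, compatibly with the projections. By Theorem \ref{th:flow}(iii), the quantity \eqref{eq:avg} for the function $a\circ\mathsf p-\bar a_\Omega$ is continuous in $\Omega$. Its infimum over $T$ is therefore upper semicontinuous, and it equals $\|\Pi(a\circ\mathsf p)-\bar a_\Omega\|_{L^2(\PP_1)}^2$. Letting $a$ range over a countable dense set, we see that \eqref{eq:cond} defines a $G_\delta$ set of domains.

If $\Omega$ is a polygon, its double is flat away from the vertices. The usual geodesic flow, with Gaussian velocities, then has the defining property of $\PP$, so our billiard flow is the usual one. By the theorem of Kerckhoff, Masur and Smillie \cite{KMS}, it is ergodic for a dense set of convex polygons. The $G_\delta$ set is therefore dense.
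\end{proof}

\end{document}
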